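# Local and Distributed Quantum Computation at Near-Unit Rate and Near-Optimal Speed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum computers with only nearest-neighbor gates pay heavily for fault tolerance, in qubits or in time. Consider a nearest-neighbor circuit of depth $T$ on $W$ qubits in $D$ dimensions, to be run with error $\varepsilon$, and let $L=\log_2(WT/\varepsilon)$. For any $\eta>0$, we prove that below a constant noise threshold it can be run on a $D$-dimensional lattice of $(1+\eta)W+L^{1+o(1)}$ qubits with time overhead $L^{1/D+o(1)}$. Classical control is also nearest-neighbor, and its running time is counted. The best earlier local scheme with constant space overhead has time overhead $\exp(O(\log^3L))$. Links of length $R\le L^{1/D}$ divide our time overhead by $R$. For machines that accept instructions and report results as they run, we prove that both bounds are optimal up to the factor $L^{o(1)}$.

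## 1 Introduction

A large quantum computer will be assembled from noisy parts, most of which can interact only with their neighbors. Van Meter and Devitt [1] surveyed the resulting designs: surface codes on a lattice, with photonic links joining small machines into a multicomputer. They noted the high cost in qubits, and the need for classical control that keeps pace with the hardware. How much of this cost does locality force on us?

We show that it forces almost no cost in qubits, and we determine the exponent of its cost in clock speed. On a plane, surface codes with lattice surgery spend $\Theta(L^2)$ qubits per logical qubit and $\Theta(L)$ steps per logical layer [2]. Our design spends $1+\eta$ qubits and $L^{1/2+o(1)}$ steps. The model is set out in the sidebar, and the requirements on the machine in the box.

---

### *sidebar:* Circuits and Noise

A *site* holds one qubit, initially $|0\rangle$, and one classical bit. A *layer* partitions the sites into *locations* of at most three sites. A location does one of the following:

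- idles, or swaps two sites;
- applies $X$, $Z$, $H$, $S$, CNOT or CCZ, possibly conditioned on one of its bits;
- measures a qubit into its bit;
- applies a classical gate to its bits.

A reset is a measurement followed by a conditional $X$. Circuits over other gates must first be compiled into this universal set.

A circuit on a lattice has *range* $R$ if the sites of each location can be ordered with consecutive lattice distances at most $R$. Range 1 means nearest-neighbor. Splitting CCZ into two-qubit gates changes only constants.

*Noise of strength $p$* selects a random set $F$ of faulty locations, with $\Pr[Y\subseteq F]\le p^{|Y|}$ for every set $Y$. In each layer the other locations act first. An adversary then acts arbitrarily on the qubits of the faulty locations and chooses the outcomes of faulty measurements. It knows $F$ and all the bits, and has a quantum memory. Bits are otherwise reliable.

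A *hit* is one qubit in one faulty location. Given $F$, a *branch* fixes a Pauli operator before and after each hit, an outcome for each measurement, and a basis state for each work qubit on entry and exit. A branch is a linear operator. By Pauli expansion, every noisy execution is a linear combination of branches, with coefficients acting on the adversary's memory.

---

### box: Criteria for a Real-Time Machine

- First, each logical site has its own *port*, a physical site that holds its bit between logical layers. Ports may depend on $W$, $T$ and $\varepsilon$, but not on the gates of the circuit.
- Second, after $O(\tau)$ steps of initialization, each logical layer takes $\tau$ physical steps. We call $\tau$ the time overhead.
- Third, between logical layers a classical user may read and overwrite the ports.
- Fourth, for every user, the transcript is within total variation distance $\varepsilon\le1/2$ of the noiseless one.

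Ordinary simulation is the special case in which the user writes the input and reads the output.

---

## 2 Architectural Models and Their Overheads

With unrestricted connectivity, constant space overhead was established by Gottesman [3] and by Fawzi, Grospellier and Leverrier [4]. The accompanying time overhead has since fallen to quasi-polynomial in $L$ [5], to $L^{1+o(1)}$ [6], and most recently to $O(L)$ [7].

Progress on lattices has been slower. Hierarchical memories route a high-rate code over small surface codes, at a rate that tends to zero [8]. Gidney and Bergamaschi [9] obtained constant rate on a line, and theirs is the best local constant-space result we know. Baspin, Fawzi and Shayeghi [10] showed, in their model of a memory, that constant rate on a plane requires correction circuits of depth $\Omega(\sqrt{\log(1/\varepsilon)})$. A recent planar design [11] dispenses with reliable bits, which we do not, but has polylogarithmic space overhead.

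**Theorem 1.** *Fix $D\ge1$ and $\eta>0$. There is $p_0>0$ such that the following holds for every $\gamma>0$. Every range-1 circuit of depth $T$ on a $D$-dimensional cube of $W$ sites has a real-time simulation with error $\varepsilon$ under noise of strength $p_0$. The simulation has range 1, occupies a cube of at most $(1+\eta)W+O(L^{1+\gamma})$ sites, and has $\tau=O(L^{1/D+\gamma})$. The implied constants depend only on $D,\eta,\gamma$.*

| Scheme | Quantum gates | Classical signals | Space overhead | Time overhead |
|---|---|---|---|---|
| Surface code [2] | 2D | unrestricted | $\Theta(L^2)$ | $\Theta(L)$ |
| Han and Liu [7] | unrestricted | unrestricted | $O(1)$ | $O(L)$ |
| Gidney and Bergamaschi [9] | 1D | unrestricted | $20$ | $\exp(O(\log^3L))$ |
| Theorem 1 | 1D | 1D | $1+\eta$ | $L^{1+o(1)}$ |
| Theorem 1 | 2D | 2D | $1+\eta$ | $L^{1/2+o(1)}$ |

In each row the circuit has the connectivity of the hardware, and $W$ is large compared with $L$. Section 5 treats longer ranges and proves the lower bound.

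The design keeps data in high-rate memories that share a processor, an idea due to Gottesman [3]. To fail with probability $e^{-L}$, a processor should survive about $L$ faults. To be fast on a lattice, it should also be shallow and occupy little more than $L$ sites.

Two recent theorems on adversarial noise come closest to supplying such a processor. For $K$ logical qubits, Breuckmann, Golowich and Vazirani [12] tolerate an almost-linear number of faults with subpolynomial time overhead, but with width $K^{5+\gamma}$. Gay and Granha Jeronimo [13] tolerate a constant fraction with width $(1+\eta)K$, but run non-Clifford gates sequentially. Both treat classical computation as free. Our main technical contribution is the ancilla factory of Lemma 1, which gives near-linear width and polylogarithmic depth together, including classical control.

## 3 Building Blocks

Until Section 3.6, circuits have unrestricted range.

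### 3.1 Code Blocks

We use a theorem of Nguyen [14]; see also [15]. There are binary $[[q,k,d]]$ CSS codes of unbounded length, with $k,d=\Omega(q)$, in which CCZ on a fixed subset of positions of three blocks performs CCZ on all $k$ logical triples.

Choose one such code $Q$. Fixing some logical qubits to $|0\rangle$ lets us take $k$ to be a power of two. Put $b=\min\{k,\lfloor(d-1)/2\rfloor\}$, so that $b\le q/2$. The ratios $q/k$ and $q/b$ are bounded by absolute constants. The length $q\ge4$ will be a large constant, on which $O(\cdot)$ may depend. The encoder of $Q$ is a CNOT circuit $G$ on $k$ inputs and $q-k$ ancillas in $|0\rangle$ or $|+\rangle$.

We concatenate in the interleaved manner of [5]. A level-0 block is a bare qubit. A level-$r$ block has logical qubits indexed by $[k]^r$ and positions indexed by $[q]^r$. Its encoder $\mathrm{Enc}$ applies the encoder of $Q$ along the last coordinate, then encodes each of the $q$ slices in a level-$(r-1)$ sub-block.

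The *cost* $\|P\|$ of a set of positions is the least total price of a cover of $P$ by sub-blocks, where a level-$i$ sub-block has price $b^i$. The whole block may be used, at price $b^r$. Cost is monotone and subadditive, and $\|P\|\le|P|$. The cost of an error is that of its support.

A block measured in the $X$ or $Z$ basis is decoded from the bottom up by syndrome lookup. This takes depth $O(r)$ and width $O(q^r)$. An error shifts the decoded value by an amount independent of the codeword.

The shift is zero if the error has cost below $b^r$. In that case its cost is the sum of its costs in the $q$ sub-blocks, so fewer than $b$ sub-blocks have cost $b^{r-1}$. The others decode correctly by induction, and $Q$ corrects the exceptions.

CNOT and CCZ are transversal at every level, and so is $S$. To see the latter, put a codeword for the all-ones string in the third block of CCZ. This gives a set $B$ of positions with
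$$\sum_{j\in B}u_jv_j=x\cdot y\pmod 2$$
whenever the words $u,v$ encode $x,y$. Hence $f(u)=\sum_{j\in B}u_j-|x|\pmod 4$ is additive in $u$, and $i^{f(u)}$ is a $\pm1$-valued character. So $S$ on $B$, followed by fixed $Z$ gates, performs $S$ on every logical qubit.

Any logical Pauli can be applied as a physical Pauli, computed in depth $O(r)$ and width $O(q^r)$. None of these operations moves an error between positions, which gives the following rule.

**Common-support rule.** Suppose that one set $P$ contains the positions of all errors and hits on a group of blocks. Under the operations above, the state remains a linear combination of Paulis supported in $P$, applied to the ideal encoded state, and all measurements decode correctly, provided $\|P\|<b^r$.

For permutations $\sigma_1,\dots,\sigma_r$ of $[k]$, let $\sigma=\sigma_1\times\dots\times\sigma_r$. Let $\Phi_r^\sigma$ be the two-block state in which logical qubit $x$ of the first block forms a Bell pair with qubit $\sigma(x)$ of the second. Following Knill [16], we teleport a block through this state by a transversal Bell measurement and a logical Pauli correction. Suppose the pair carries a Pauli error, and $P$ contains its support and all hits on the pair.

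- **(T1)** For arbitrary input, each branch has the form $E\,\mathrm{Enc}\,M$, where $E$ is a Pauli supported in $P$ and $M$ is some linear map. This holds because only a logical Pauli is applied to the output block.
- **(T2)** For an encoded input with a Pauli error, the logical action is $\sigma$ times a Pauli. That Pauli is trivial if $P$ and the input's errors and hits together cost less than $b^r$.

### 3.2 Factories

Encoded ancillas can be distilled in batches by running a second code across them [17, 6]. Checking an array along both rows and columns is familiar from verifiable secret sharing [18]. We combine the two ideas recursively. The outputs of a factory may all fail together, so we arrange that each factory serves only one row or one column.

**Lemma 1.** *There is an absolute constant $c_1$ with the following property. For all $r$ and $\sigma$, a circuit of width $O((c_1q)^r)$ and depth $O(r^2+1)$ prepares $k$ copies of $\Phi_r^\sigma$. In each branch with $s$ hits, the output is correct up to a scalar and a Pauli error. The errors on all $2k$ blocks lie in a single set of cost at most $4^rs$.*

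*Proof.* For $r=0$, prepare $k$ bare Bell pairs. For $r\ge1$, let $\sigma'=\sigma_1\times\dots\times\sigma_{r-1}$. We build an array of level-$(r-1)$ blocks with $q$ rows and $2q$ columns.

1. Each row prepares one copy of $\Phi_r^\sigma$, using its own level-$(r-1)$ factories. It takes $k$ copies of $\Phi_{r-1}^{\sigma'}$, permutes their second halves by $\sigma_r$, and applies $G$ transversally on each side. Each ancilla block for $G$ comes from a further pair, by measuring one half and correcting the other.
2. Each column prepares $q$ copies of $\Phi_{r-1}^{\mathrm{id}}$ in its own factories, and teleports its blocks through them.
3. Each column applies $G^{-1}$ transversally. The rows at the $|0\rangle$ and $|+\rangle$ inputs of $G$ are measured in the $Z$ and $X$ bases respectively. The other $k$ rows are kept.
4. The controller finds a logical Pauli on the array before step 3 that is consistent with the decoded outcomes. It must be supported on the union of a set $I'$ of at most $b$ rows and a set $J'$ of columns, with $|J'|$ minimal. The controller undoes its effect on the kept rows.

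*The ideal circuit.* Relabel the logical qubits of the second halves by $\sigma'$. At each logical index $x\in[k]^{r-1}$, every row then holds the same $2q$-qubit state $\theta$. This is the uniform superposition over a linear code $\Theta\subseteq\mathbb F_2^{2q}$.

The array holds the uniform superposition over all matrices with rows in $\Theta$. Left multiplication by the binary matrix $G^{-1}$ permutes these matrices, so step 3 leaves $\theta^{\otimes k}$ in the kept rows. A Pauli error shifts the $Z$ outcomes of a measured row from $\Theta$ to a coset of $\Theta$. The same holds for $X$ outcomes and $\Theta^\perp$.

*Resources.* We use at most $q\lceil2q/k\rceil+2q\lceil q/k\rceil$ smaller factories, which is an absolute constant times $q$.

Step 4 has $O(1)$ candidates $(I',J')$, and taking all columns always succeeds. Each candidate is tested by a lookup at every $x$, followed by an AND tree. The choice is broadcast, and further lookups give the correction. Each level therefore adds width $O(q^r)$ and depth $O(r)$, and the stated bounds follow.

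*Errors before correction.* The circuit consists of Clifford gates, measurements and conditional Paulis, so all errors in a branch are Paulis. Charge to a row the hits in its factories and on its blocks, up to their measurement in step 2. Charge to a column the hits in its factories and on everything they produce.

Call a row or column with $s'$ hits *bad* if $4^{r-1}s'\ge b^{r-1}/2$. Let $I$ and $J$ be the sets of bad rows and columns. If $|I|>b$, then $4^rs\ge b^r$, and the whole block serves as the required set. So assume $|I|\le b$.

By induction and the common-support rule, a good row completes step 1 correctly, with errors of cost below $b^{r-1}/2$. By (T2), logical errors after step 2 are confined to the rows $I$ and columns $J$. By (T1), the remaining physical errors in column $j$ lie in a set $P_j$ of cost at most $4^{r-1}s_j$, where $s_j$ counts that column's hits. Physical errors from the rows are gone.

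Good columns decode correctly in step 3. A decoding shift in a bad column is equivalent to a further logical Pauli in that column. Thus $(I,J)$ is a successful candidate in step 4, and $|J'|\le|J|$.

*Errors after correction.* Fix $x$. Let the $q\times2q$ binary matrix $E$ be the $X$ part of the product of the true and guessed logical errors. Let $G_0$ and $G_1$ be the submatrices of $G^{-1}$ that give the $Z$-measured rows and the kept rows. Both errors explain the outcomes, so every row of $G_0E$ lies in $\Theta$.

A vector $v$ supported on $I\cup I'$ has weight at most $2b<d$, so $G_0v=0$ implies $G_1v=0$. There is therefore a matrix $N$ with $G_1v=NG_0v$ for all such $v$.

Every column of $E$ outside $J\cup J'$ is such a vector. Hence $G_1E+NG_0E$ vanishes outside $J\cup J'$. The rows of $NG_0E$ lie in $\Theta$, so they stabilize $\theta$. The residual error $G_1E$ is thus equivalent to one supported on the columns $J\cup J'$. The same argument with $G^{\mathsf T}$ and $\Theta^\perp$ handles the $Z$ part.

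The kept rows are the output pairs, and each column is one of their sub-blocks. Take the whole sub-blocks indexed by $J\cup J'$, together with $P_j$ in each other column. This set contains all output errors, and its cost is at most
$$4^{r-1}\sum_{j\notin J}s_j+2|J|\,b^{r-1}\le4^{r-1}\sum_{j\notin J}s_j+4^r\sum_{j\in J}s_j\le4^rs.\qquad\blacksquare$$

### 3.3 Gates

Transversal CCZ and fresh ancillas give universal computation [19], and a small set of permutations gives access to individual logical qubits [6, 12]. We need a fully parallel version. Let $K=k^m$.

**Lemma 2.** *Any layer on $K$ sites can be applied to a level-$m$ block using $O(m)$ factory calls and operations from Section 3.1, on $O(1)$ blocks at a time.*

*Proof.* Measuring half of a pair and applying a logical Pauli gives a block in $|+\rangle^{\otimes K}$, or in any basis state $|\mu\rangle$ chosen by the controller. CCZ with an all-ones block gives CZ. To apply $H$ to all qubits of a block, apply CZ between it and a $|+\rangle$ block, measure it in the $X$ basis, and correct the new block by $X$ gates.

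We thus have blockwise Toffoli gates and controlled swaps. With control $|\mu\rangle$, a controlled swap exchanges any chosen subset of logical qubits with a scratch block.

Write logical addresses as $\log_2K$ bits. Flipping one address bit is a permutation of the form $\sigma$, so teleportation implements it. To exchange selected pairs of addresses that differ in this bit, move them to a scratch block, flip the bit there, and move them back. A Beneš network [20] writes any permutation as $2\log_2K-1$ such exchanges.

Now take each gate type in turn. Move its first, second and third operands into separate scratch blocks, align them by permutations, and apply the blockwise gate. Then reverse the moves. The other scratch qubits never interact with the data.

For a measurement, measure the scratch block and prepare it again from the result. The controller holds the layer's bits, applies its classical gates, and omits from $\mu$ any gate whose condition is false. $\blacksquare$

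### 3.4 Processors

Data can enter and leave a concatenated code one level at a time, as in work on fault-tolerant input and output [21]. Here we bound the damage in the worst case. For a circuit $U$ with given initial bits, write $U_y$ for its Kraus operator with measurement record $y$.

**Lemma 3.** *For every $\delta>0$ there is $k$ such that the following holds for all large $K=k^m$. Every circuit $U$ of depth $\Delta\ge1$ on $K$ sites has an implementation with unencoded input and output, width at most $K^{1+\delta}$, and depth $\Delta\,\mathrm{polylog}\,K$. Each branch with $s<K^{1-\delta}$ hits is a linear combination of operators $E'U_yE$. Here $y$ is the reported record, and $E,E'$ are Paulis of weight at most $K^\delta s$.*

*Proof.* We encode the input through a $k$-ary tree, run $U$ by Lemma 2, and decode through a second tree.

A level-$r$ encoding node teleports each of its $k$ input blocks, adds ancilla blocks and applies $G$. A level-$r$ decoding node teleports each of its $q$ sub-blocks, applies $G^{-1}$ and measures the ancilla blocks. It then applies the correction of $Q$ at each logical index. Every node has its own factories.

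The total width is $O(\sum_rk^{m-r}(c_1q)^r)=O((c_1q)^m)$, and the depth is $\Delta\,\mathrm{poly}(m)$. Put $t_r=b^r/(4^rq)$. Since $c_1q/k$ and $4k/b$ are bounded by absolute constants, we can choose $q$ so large that, for large $m$, the width is at most $K^{1+\delta}$ and
$$k^r/t_r=q(4k/b)^r\le K^\delta\qquad(1\le r\le m).\tag{1}$$
In particular $s<t_m$.

Charge each hit to the node, or the middle stage, in which it occurs. Hits on a waiting block go to its producer, and hits on an input qubit go to its first node. Call a level-$r$ node *sound* if it has fewer than $t_r$ hits. Both roots are sound. By Lemma 1, a sound node's own errors lie in a set of level-$(r-1)$ positions of cost below $b^r/(4q)\le b^{r-1}/8$.

Call a leaf *damaged* if it lies below an unsound node. An unsound level-$r$ node has $k^r$ leaves and at least $t_r$ hits. By (1), at most $K^\delta s$ leaves are damaged.

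*Encoding.* We claim that the subtree of a sound node acts as $E\,\mathrm{Enc}\,M$, where $E$ has cost below $b^r/4$ and $M$ acts only on damaged leaves.

The output of a sound child, or a bare input, is teleported correctly, by induction and (T2). For an unsound child, (T1) gives an encoded block with some operator applied to that child's leaves. In both cases only the node's own physical errors remain. The circuit $G$ spreads them over at most $q$ sub-blocks, for a total cost below $b^r/4$.

*Computation.* The middle stage adds cost at most $4^ms<b^m/4$. By the common-support rule it applies $U_y$ and leaves errors of cost below $b^m/2$.

*Decoding.* Let a sound node receive an error of cost below $b^r/2$. Fewer than $b$ sub-blocks have cost $b^{r-1}/2$ or more. By (T2), only these can acquire logical errors when teleported, and $Q$ corrects them. The outputs have errors of cost below $b^{r-1}/8$, so the argument repeats at each sound child. The subtree of an unsound child applies some operator to its own leaves.

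The branch is therefore a linear combination of operators $M'U_yM$, with $M$ and $M'$ supported on damaged leaves. Expanding these in Paulis completes the proof. $\blacksquare$

### 3.5 Memories

The processor can decode any code for us, so the memory code needs no fault-tolerant gates of its own.

**Lemma 4.** *For every $0<\delta<1$ there is $\beta>0$ such that, for all large $n$, some code encodes $n$ qubits in at most $(1+n^{-\beta})n$ qubits and has a unitary decoder $\mathcal D$ with*
$$\mathcal D\,E\,\mathrm{Enc}\,|\psi\rangle=|\psi\rangle\otimes|\mathrm{syn}\,E\rangle\tag{2}$$
*for every Pauli $E$ of weight at most $n^{1-\delta}$. The second factor is independent of $\psi$, and is $|0\cdots0\rangle$ for $E=I$. Both $\mathcal D$ and $\mathcal D^{-1}$ have circuits of width $n^{1+\delta}$ and depth $n^\delta$.*

*Proof.* For $v=2^\kappa-1$ and $4e<v$, binary quantum Reed–Solomon codes [22] have parameters $[[\kappa v,\kappa(v-4e),\ge2e+1]]$. They can be decoded in polynomial time. A unitary decoder inverts the Clifford encoder and applies a reversibly computed correction, using $\mathrm{poly}(v)$ gates and ancillas.

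Take $e=\lceil v^{1-\delta/4}\rceil$ and concatenate a constant number $u$ of times. The result has rate $1-O(v^{-\delta/4})$. By the cost argument of Section 3.1, it corrects all errors of weight below $e^u$.

Choose $v$ so that this code encodes $\Theta(n^{1-\delta/2})$ qubits. Then $e^u>n^{1-\delta}$ for large $n$. Use just enough copies to hold $n$ qubits, and count spare logical qubits as part of the syndrome. Decoding level by level takes depth $\mathrm{poly}(v)$ and width $n\,\mathrm{poly}(v)$. Since $v\le n^{1/u}$, a large enough $u$ gives the bounds. $\blacksquare$

### 3.6 Routing

Every permutation of a $D$-dimensional box is a product of $2D-1$ permutations, each moving sites along one axis [23]. A line of length $\ell$, cut into segments of length $\lceil\rho/2\rceil$, is sorted by $O(1+\ell/\rho)$ odd–even rounds of merging adjacent segments [24]. Each merge is a permutation, hence a product of two layers of swaps, and these have range at most $\rho$.

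It follows that **any layer on a box with sides at most $\ell$ can be executed in $O(1+\ell/\rho)$ layers of range $\rho$.** We place the operands of each location consecutively along a path through the box, apply the layer, and move them back. Swaps carry errors without spreading them, so a hit during routing is a single hit on the qubit being carried.

## 4 Software Control of the Full Machine

We now build one stage of simulation and then stack stages, as in [5, 9]. The offline task is to lay out and schedule a stage. The online task is to contain its faults.

One failure in a stage corrupts many simulated locations, so we need a wider class of noise. In *$(p,w)$-noise* there is a fixed family of sets of locations, called *bursts*. Each burst has at most $w$ locations, and each location lies in at most $w$ bursts. Any $j$ given bursts are all active with probability at most $p^j$, and the faulty locations are those in active bursts. Physical noise is $(p,1)$-noise.

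**Lemma 5.** *There is $\delta_0\in(0,1/18]$, depending only on $D$, such that for each $0<\delta\le\delta_0$ there is $\beta>0$ with the following property. Let $a$ be large and $n=a^D$. Every circuit $C$ of range at most $a$ on a cube of side $\ell$ has a range-1 simulation $C'$, with fixed ports, such that:*

1. *$C'$ occupies a cube of side at most $(1+n^{-\beta})\ell+n^{1/D+O(\delta)}$;*
2. *each layer of $C$ takes $n^{1/D+O(\delta)}$ steps;*
3. *under $(n^{-4},n^\delta)$-noise, $C'$ has exactly the transcript distribution of $C$ under some $(\exp(-n^{1-6\delta}),n^3)$-noise.*

*The constants in $O(\delta)$ depend only on $D$.*

### 4.1 Offline Control

*Proof of parts 1 and 2.* Divide the cube into *tiles* of side $a$, padding with idle sites. Store each tile's qubits in the code of Lemma 4, and its bits in the bits of the same memory sites.

In each layer, group the locations according to the set of tiles they touch. Each group defines a *job* on at most three tiles. The job applies $\mathcal D$ to each tile, executes the group's locations, resets the syndromes, and applies $\mathcal D^{-1}$. Work qubits are reset before use.

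Every tile takes part in at least one job and at most $O(1)$ jobs per layer. In an initial layer 0, each tile has one job that resets and encodes it.

We run each job by Lemma 3 with $K=\Theta(n^{1+\delta})$. This needs at most $n^{1+3\delta}$ sites and depth $n^{2\delta}$. Put $g=\lceil n^{4\delta/D}\rceil$. A *module* holds the memories of a cube of $g^D$ tiles, together with one processor. The processor adds a fraction of at most $n^{-\delta}$ to its volume. After decreasing $\beta$, a module therefore fits in a cube of side at most $(1+n^{-\beta})ga$. This proves part 1.

Assign each job to a module containing one of its tiles. Its other tiles lie in the surrounding box of $3^D$ modules. Color the modules by their coordinates modulo 3, so that boxes around modules of one color are disjoint.

The colors take turns. Each active module runs its $O(g^D)$ jobs in sequence, routing each layer within its box in $O(ga)$ steps. The total is $O(g^D\cdot n^{2\delta}\cdot ga)=n^{1/D+O(\delta)}$ steps, which we pad to a fixed length. $\blacksquare$

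### 4.2 Online Control

We use level reduction in the manner of Aliferis, Gottesman and Preskill [25]. A normalization step like the one below also appears in [13].

*Proof of part 3.* A *cell* is a pair $(A,\nu)$ of a tile and a layer of $C$. Its hits are those occurring during the simulation of layer $\nu$, either on the memory of $A$ or within a job involving $A$. Call the cell *bad* if it has at least $t=n^{1-4\delta}$ hits.

The burst of this cell consists of the locations of $C$, in layers $\nu$ and $\nu+1$, that touch $A$ or a tile sharing a job with $A$ in that layer. It is active when the cell is bad. Each burst has at most $n^3$ locations, and each location lies in at most $n^3$ bursts.

*Probability.* At each step, at most $n^{1+O(\delta)}$ qubits count toward a given cell. For small $\delta_0$, at most $n^3$ bursts of $C'$ can therefore hit it.

A burst of $C'$ causes at most $3n^\delta$ hits, and a hit counts toward at most three cells. So $j$ given cells can all be bad only if at least $z=\lceil jt/(9n^\delta)\rceil\ge j$ bursts are active, out of at most $jn^3$. This has probability at most
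$$\binom{jn^3}{z}n^{-4z}\le(e/n)^z\le\exp(-jn^{1-6\delta}).$$

*Error weights.* Fix the faults of $C'$. Use $\mathcal D$ to view each memory as its logical qubits tensored with a syndrome register. Regard syndromes and work sites as part of the adversary's memory.

By Lemma 3, a job with fewer than $t$ hits is ideal up to input and output errors of weight at most $K^\delta t\le n^{1-2\delta}$. An ideal job ends by encoding, whatever its input. Hence, if $(A,\nu)$ is good, tile $A$ ends layer $\nu$ in the span of encoded states with errors of weight at most $2n^{1-2\delta}$. We call this the invariant.

Call $A$ *healthy* in layer $\nu$ if $(A,\nu-1)$ and $(A,\nu)$ are both good. Whenever a healthy tile is decoded, its errors come from its previous job, from waiting, and from the present job. Their weight is at most $2n^{1-2\delta}+2t\le n^{1-\delta}$.

By (2), waiting does not change the logical qubits of a healthy tile. Likewise, a job whose tiles are all healthy applies the ideal Kraus operator to their logical qubits. A location outside all active bursts touches only tiles whose jobs are all of this kind. Its qubits therefore undergo that location and nothing else.

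*Exactness.* Fix the bits at the start of the layer, purify the adversary, and keep all measurement records. The simulated layer is then an isometry. Summing over branches shows that, on states satisfying the invariant, it has the form
$$V=\sum_yU_y\otimes|y\rangle\otimes B_y .$$
Here $U_y$ is the ideal Kraus operator of the non-faulty locations of $C$, and $y$ is their reported record. The operator $B_y$ acts on the qubits of the faulty locations and on the adversary's memory.

The operators $U_y^\dagger U_y$ are nonzero orthogonal projectors summing to the identity. So $V^\dagger V=I$ forces every $B_y$ to be an isometry, which is a permitted move of an adversary against $C$. The bits of $C$ are processed reliably, except for the outcomes of faulty measurements.

Finally, a tile with a good initial cell starts in the logical zero state. For any other tile, all locations touching it in layer 1 are faulty, so the adversary can supply its state. The argument holds for arbitrary bits at the start of each layer, and hence for every user. $\blacksquare$

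### 4.3 The Complete Stack

*Proof of Theorem 1.* Apply Lemma 5 to the given circuit, with $\delta\le\delta_0$ small compared with $\gamma$. Choose the least $a_1$, above a constant depending on $D,\eta,\gamma$, for which $n_1=a_1^D$ satisfies $n_1^{1-6\delta}\ge2L$.

Apply the lemma repeatedly to the resulting circuit, now with parameter $\delta_0$ and with
$$a_{i+1}=\lceil\ln^2n_i\rceil,\qquad n_{i+1}=a_{i+1}^D .$$
Stop at the first stage $h$ with $a_h\le a_*$. Here $a_*<a_1$ is a large constant depending only on $D$ and $\eta$. Every stage has $a_i\ge\ln^2a_*$, so the lemma applies.

For large $a_*$ and $a_1$, and each $i<h$, we have
$$\exp(-n_{i+1}^{2/3})\le n_i^{-4},\qquad n_{i+1}^3\le n_i^{\delta_i},$$
where $\delta_i$ is the parameter of stage $i$. Thus the noise delivered by stage $i+1$ is acceptable to stage $i$. Physical noise of strength $p_0=a_*^{-4D}$ is acceptable to stage $h$, and $p_0$ does not depend on $\gamma$.

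By part 3, the given circuit runs without faults unless a cell of the first stage is bad. Tiles consisting only of padding never interact with it, so at most $W(T+1)$ cells matter. The failure probability is at most $W(T+1)e^{-2L}\le\varepsilon$.

Time overheads multiply. The first stage costs $O(L^{1/D+O(\delta)})$. Since $n_{i+1}\le\sqrt{n_i}$, the remaining stages together cost $\mathrm{poly}(n_2)=\mathrm{polylog}\,n_1$. This gives $\tau=O(L^{1/D+\gamma})$.

The product of the factors $1+n_i^{-\beta}$ is at most $1+\eta'$ for any chosen $\eta'>0$, once $a_*$ and $a_1$ are large. The final side length is then at most $(1+\eta')W^{1/D}+O(L^{1/D+O(\delta)})$. Taking the $D$th power, with $\eta'$ and $\delta$ small, gives the bound on sites. $\blacksquare$

## 5 Networks and the Limits on Speed

The multicomputers of [1] add links between distant qubits. We model links of length $R$ as gates of range $R$. This assumes that they operate in parallel, in constant time and below threshold, after purification if necessary. We also let the logical circuit have a longer range.

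**Theorem 2.** *Theorem 1 extends to logical circuits of any range $\Lambda$ and to hardware of range $1\le R\le L^{1/D}$, with the same bound on sites and*
$$\tau=O\!\left(\frac{\Lambda+L^{1/D}}{R}\,L^\gamma\right).$$

*Proof.* We may assume $\Lambda\le DW^{1/D}$. There are $2^D$ shifted partitions into boxes of side $O(\Lambda)$ such that every location lies within a box of one of them. By Section 3.6, each layer becomes $O(1+\Lambda/a_1)$ layers of range $a_1$, which Lemma 5 accepts. The depth grows by a factor $O(W)$, so $L$ changes by at most a constant factor.

If $R\le L^{\gamma/2}$, or if $L$ is bounded, the range-1 construction with $\gamma/2$ in place of $\gamma$ now suffices. Otherwise let the first stage route with range $\rho=\lfloor R/L^{\gamma/2}\rfloor$. Its time overhead falls to $n_1^{O(\delta)}a_1/\rho$.

Each later stage must now accept a circuit of some range $\rho'$ that may exceed its tile size. Keep its layout, but apply the gates of each job directly, without routing. A job's tiles lie within distance $O(\rho'+ga)$ of its processor, so the new range is at most $\rho'n^2$.

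A tile belongs to at most $n$ jobs, and a processor serves at most $g^Dn$. Greedily color the jobs so that those sharing a tile or a processor run at different times. This gives time overhead $n^{1+O(\delta)}$. Bursts now have $O(n^2)$ locations, each location lies in $O(n)$ bursts, and at most $n^3$ incoming bursts can hit a cell. Section 4.2 therefore applies unchanged.

Together, the later stages multiply both range and time by $\mathrm{polylog}\,L$. The final range is at most $R$ for large $L$, and the bound on $\tau$ follows. $\blacksquare$

With links of length $L^{1/D}$, lattice circuits run with space overhead $1+\eta$ and time overhead $L^{o(1)}$. For these circuits this improves on the $O(L)$ of [7]. We do not improve that bound for arbitrary circuits on unrestricted hardware.

For the converse we combine light cones with a nonlocal game, in the spirit of [26].

**Theorem 3.** *Suppose that each location, independently with probability $0<p<1$, is followed by a reset of its qubits to $|0\rangle$. Consider a $D$-dimensional machine of range $R$ that simulates, in real time and with error $\varepsilon$, all range-1 circuits of depth $T$ on a cube of $W$ sites. However many sites it uses,*
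$$(R\tau)^D\ge c_D\min\left\{W,\;T,\;\frac{\log(1/(4\varepsilon))}{\log(1/p)}\right\}$$
*for a constant $c_D>0$.*

*Proof.* In three logical layers, influence travels a distance of at most $\rho=6R\tau$. A ball of radius $2\rho$ contains at most $B=(4\rho+1)^D\le(25R\tau)^D$ sites. If $\min\{W,T\}$ is below a suitable constant times $B$, we are done.

Otherwise, take $2B+1$ consecutive logical sites along a path. A greedy choice finds three whose ports are pairwise more than $2\rho$ apart. Prepare a GHZ state on these three sites in depth $O(B)$.

The user now plays Mermin's game [27], writing a uniformly random three-bit string of even parity to the three ports. The last three layers apply $S$ conditioned on the local bit, then $H$, then measurement. Without noise, the parity of the answers always equals the OR of the questions. Players who share only classical information lose with probability at least $1/4$.

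With probability at least $p^{3B}$, every qubit within distance $\rho$ of these ports is reset in the step before the questions arrive. Condition on this event and on all the bits at that time. The three balls are disjoint and in a product state. Each answer depends only on its own ball, its own question and independent noise, so the game is lost with probability at least $1/4$.

Hence $\varepsilon\ge p^{3B}/4$, which gives the claim. $\blacksquare$

For fixed $p$, with $\varepsilon\le1/(WT)$ and $W,T\ge L$, Theorem 3 gives $\tau=\Omega(L^{1/D}/R)$. In this regime, the best real-time overhead for lattice circuits is therefore $L^{1/D+o(1)}/R$ for every $1\le R\le L^{1/D}$.

## 6 Conclusion

Below a constant noise threshold, a nearest-neighbor quantum computer can devote all but an arbitrarily small fraction of its qubits to data. Its logical clock period can at the same time be $L^{1/D+o(1)}$, essentially the time a signal needs to cross a region of $L$ sites. No number of extra qubits improves this exponent for a real-time machine, while longer links shorten the period in proportion to their length.

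These results are asymptotic. The constants are large and we have not estimated the threshold, so we claim no advantage over surface codes at present sizes. The construction also assumes reliable classical bits and a precomputed schedule.

Two questions remain open. Can the same overheads be achieved when the bits are noisy? And can a machine that reports nothing until the end of a computation run faster than one that must answer after every layer?
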